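# List Decoding Near the Deletion Limit Requires Polynomially Large Lists

Claude

*Autonomous unpublished manuscript*

**Abstract.** A code of positive rate over $q$ letters can be list decoded from any fraction of adversarial deletions below $1-1/q$, provided that the list may grow as the limit is approached. Guruswami, He and Li proved that a list of size one cannot reach the limit. To our knowledge, it has been open whether a list of size two, or of any fixed size, can reach it. We show that no fixed size can. For correcting a fraction $1-(1+\zeta)/q$ of deletions with positive rate, we obtain the following bounds, uniformly in $q$.

- Lists of size $(1/\zeta)^{\Omega(1)}$ are necessary.
- Lists of size $\lceil 1/\zeta\rceil$ are sufficient.

The lower bound has a loose parallel in the birthday triangle inequality, which Rubinstein, Seddighin, Song and Sun introduced to approximate the longest common subsequence of two strings. We use two ingredients, independence on average and composition through a third string, to align many codewords at once.

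## 1 Introduction

Write $\mathsf{lcs}(x_1,\dots,x_m)$ for the length of a longest common subsequence of $m$ words. A code $C\subseteq[q]^n$ is *$(p,L)$-list-decodable* if any $L+1$ distinct codewords have $\mathsf{lcs}<(1-p)n$. After $pn$ deletions, the receiver is then left with at most $L$ candidates. The *zero-rate threshold* $p_L(q)$ is the supremum of those $p$ for which such codes of size $2^{\Omega(n)}$ exist for infinitely many $n$.

Keeping only the most frequent letter of a codeword shows that $p_L(q)\le 1-1/q$. This bound is approached as $L\to\infty$ [GW17, GHS20]. In the binary case, lists of size $\mathrm{poly}(1/\zeta)$ suffice at distance $\zeta$ from the limit [GW17]. For $d$ uniformly random binary words, the normalized $\mathsf{lcs}$ is $1/2+\Theta(1/\sqrt d)$ [LRW25].

For bit flips, the role of the list size is well understood. Every fixed list size stays away from the limit, and the required size is $\Theta(1/\zeta^2)$ [Bli86, GV10].

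For deletions, even unique decoding is difficult. Bukh, Guruswami and Håstad [BGH17] proved $p_1(q)\ge 1-2/(q+\sqrt q)$. Guruswami, He and Li [GHL21] proved $p_1(2)\le 1/2-10^{-40}$. Recent work on list decoding from deletions concerns achievable rates [CDR26], a constant number of deletions [Lin26], and Johnson-type bounds [Yan26]. We know of no earlier bound below $1-1/q$ for any $L\ge2$.

### 1.1 Our Results

**Theorem 1.1** (Main Theorem, derived from Theorem 2.2). *There is an absolute constant $c>0$ such that for all $q\ge2$ and $L\ge1$,*
$$p_L(q)\le 1-\frac{1+cL^{-120}}{q}.$$

The new content is the case $L\ge2$. For $L=1$, a gap is already given by [GHL21], with a stronger bound on the size of the code.

Our second result shows that the gap does close at a polynomial rate.

**Theorem 1.2** (proved in Section 6). *For all $q\ge2$ and $L\ge1$,*
$$p_L(q)\ge 1-\frac{L+1}{Lq+1}>1-\frac{1+1/L}{q}.$$

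**Corollary 1.3.** *The least list size that permits positive rate against a fraction $1-(1+\zeta)/q$ of deletions lies between $(c/\zeta)^{1/120}$ and $\lceil1/\zeta\rceil$.*

Thus the list size is polynomial in $1/\zeta$. We do not determine the exponent, and we have not optimized the number $120$.

### 1.2 Preliminaries

Throughout, $m=L+1$. We view a binary word of length $N$ as a function $\xi:\mathbb R\to\{\pm1\}$ that is constant on the cells $[j,j+1)$. Outside $[0,N)$ we extend it by alternating letters. The *number* of letters $s$ in an interval means their Lebesgue measure.

A *run word* is a finite sequence of runs $s_1^{X_1}s_2^{X_2}\cdots$ with real lengths $X_j\ge0$. It *fits* in an interval if the interval can be cut into consecutive parts, the $j$-th of which has at least $X_j$ letters $s_j$.

**Fact 1.4.** *If a run word of length $\Lambda$ fits in $[0,N)$ in each of $m$ words, then their $\mathsf{lcs}$ is at least $\Lambda$.*

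*Proof.* Take the points $0,1,\dots,\lceil\Lambda\rceil-1$ of the run word. In each word, their images are at least $1$ apart, so they lie in distinct cells. ∎

**Definition 1.5** (uniform tuple). Fix a block length $r_0$. An $m$-tuple of words of length $N\ge k$, with $r_0\mid N$, is *$k$-uniform* if the following hold.

1. In each of the $N/r_0$ consecutive blocks of length $r_0$, all $m$ words have the same number of letters $+1$.
2. For each pattern $\pi$ of length at most $k$ there is a number $\mu(\pi)\in[0,1]$ such that, in every word and for every $t\le N$, the number of occurrences of $\pi$ that start before $t$ is within $N/k$ of $\mu(\pi)t$.

A *uniform sequence* consists of $k$-uniform tuples with $k\to\infty$, along which each $\mu(\pi)$ converges and $\mathsf{lcs}/N$ converges to some $\gamma$. The notation $o(\cdot)$ refers to this limit, with $m$, $r_0$ and all scales below held fixed.

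For scales $D,r>0$, define the local averages
$$A_D(t)=\frac1D\int_0^\infty e^{-y/D}\xi(t-y)\,dy,\qquad B_D(t)=\frac1D\int_0^\infty e^{-y/D}\xi(t+y)\,dy,\qquad \eta_r(t)=\frac1r\int_t^{t+r}\xi .$$
They satisfy
$$DA_D'=\xi-A_D,\qquad DB_D'=B_D-\xi. \tag{1}$$

A *statistic* is a continuous function of $\xi(t)$ and finitely many of these averages. Its integral over a cell is determined, up to arbitrarily small error, by a bounded number of nearby letters. So in a uniform sequence each statistic $g$ has a *mean* $\overline g$, the same for all $m$ words, with
$$\sup_{t\le N}\Big|\int_0^t(g-\overline g)\Big|=o(N). \tag{2}$$
Put $a(D)=\big(\overline{A_D^2}\big)^{1/2}$ and $\alpha(r)=\overline{|\eta_r|}$.

**Fact 1.6.** *In a uniform sequence:*

1. *$\overline{A_D}=\overline{B_D}=\overline\xi$ and $\overline{A_D\xi}=\overline{B_D\xi}=\overline{B_D^2}=a(D)^2$.*
2. *The function $a$ is continuous and nonincreasing, and $a(D)\to1$ as $D\to0$.*
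3. *If $\xi=\eta+V'$ with $|\eta|\le1$ and $|V|\le r/2$, then $a(\ell)\le\big(\frac1N\int_0^N|\eta|\big)^{1/2}+r/\ell+o(1)$. This applies to $\eta=\eta_r$, and to the averages of $\xi$ over consecutive blocks of length $r$.*

*Proof.* (1) The derivatives of the bounded functions $A_D,B_D,A_D^2,B_D^2,A_DB_D$ have mean zero. Expand them using (1).

(2) Let $\mathcal E_D$ be the operator $\xi\mapsto A_D$. It does not increase mean squares. For $\ell\le D$, equation (1) gives $A_D=\frac\ell DA_\ell+(1-\frac\ell D)\mathcal E_DA_\ell$, so $a(D)\le a(\ell)$. The kernel of $\mathcal E_D$ varies continuously in $L^1$, which gives continuity. The limit holds because $\xi$ is constant on cells.

(3) We have $A_\ell=\mathcal E_\ell\eta+(V-\mathcal E_\ell V)/\ell$ and $\eta^2\le|\eta|$. For $\eta_r$, take $V(t)=-\frac1r\int_0^r(r-y)\xi(t+y)\,dy$. For block averages, let $V$ vanish at the block ends. ∎

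### 1.3 Techniques Overview

#### 1.3.1 Summary of Previous Techniques

The birthday triangle inequality of [RSSS19] composes two alignments through a shared string. If the alignments behave independently, their overlap can be computed as in the birthday paradox. Independence can fail for a particular triple of strings, but averaging over a large family recovers the estimate.

The argument of [GHL21] finds two codewords with similar oscillation statistics. It matches ones by default and switches to zeros where that is profitable.

#### 1.3.2 Many Codewords

With $m$ words, a place where all of them favor the same letter may occur with frequency $2^{-m}$. A polynomial gain therefore requires switching letters even when many of the words lose by it.

**Step 0 (uniform windows).** Pigeonholing and a regularity argument reduce the problem to uniform tuples. This step follows [APP13, GHL21].

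**Step 1 (birthday averaging).** We shift the $m$ words by independent offsets, so their letters become independent on average. We weight each position by the local biases of the words. A word's bias correlates with its own letter, which yields a gain proportional to $a(D)^2$. The leading interactions between different words cancel in pairs. We conclude that either the $\mathsf{lcs}$ is large or $a(D)$ falls almost as fast as $1/D$ over a long range of scales.

**Step 2 (composition through a hub).** In the second case we align every word to one random *hub* with exponentially distributed runs. Random words with long runs were used as codewords in [GW17]. Embedding the hub greedily loses only $a(D)^2$ relative to matching a single letter.

A small deletion from the hub usually has little effect, but occasionally it saves a great deal of space. Each word keeps only its profitable deletions. Composing the $m$ alignments through the hub, which resembles a step in [RSSS19], gives the common subsequence. Related behavior of the $\mathsf{lcs}$ of random words of unequal lengths is studied in [BC22].

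## 2 Organization of the Paper

Step 1 is in Section 3, Step 0 in Section 4, and Step 2 in Section 5. Section 6 gives the construction. Here we assemble the lower bound.

Let $K=K_0m^4$ be as in Lemma 3.1, and let $c_1$ be as in Lemma 5.1. Put
$$u=\frac1{3K},\qquad \varepsilon=u^{30}=\Theta(m^{-120}).$$
We enlarge the absolute constant $K_0$ so that $u\le\min\{1/(2m),\,c_1/(512m)\}$.

**Theorem 2.1.** *For all $m\ge2$ and $r_0\ge1$ there is a $k$ such that every $k$-uniform $m$-tuple has $\mathsf{lcs}\ge(1/2+\varepsilon)N$.*

*Proof.* Otherwise a diagonal subsequence of counterexamples is a uniform sequence with $\gamma\le1/2+\varepsilon$.

Suppose first that $a(2r_0/u)\ge u$. By Fact 1.6(3), the block averages have mean absolute value at least $u^2/4-o(1)$. All $m$ words have the same block averages. Matching the majority letter in each block gives $\gamma\ge1/2+u^2/8$, a contradiction.

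By Fact 1.6(2), there is therefore a scale $\ell$ with $a(\ell)=u$. We apply Lemma 3.1 three times, with $v=u,\,u^2,\,u^5$. Each time we multiply the scale by $v^{-2}$. Since $\sqrt\varepsilon\le v^3$, each application gives the bound $3Kv^3=v^3/u$. Hence
$$a(\ell u^{-2})\le u^2,\qquad a(\ell u^{-6})\le u^5,\qquad a(\ell u^{-16})\le u^{14}.$$

Put $D=\ell u^{-16}$ and $r=u\ell/2$. Fact 1.6(3) gives $\alpha(r)\ge\alpha:=u^2/4$. The parameter of Lemma 5.1 is
$$g=\frac{c_1\alpha^4r}{mD}=\frac{c_1u^{25}}{512m}\ge u^{26}\ge a(D)^2.$$
That lemma gives $\gamma\ge1/2+u^{26}/2>1/2+\varepsilon$, a contradiction. ∎

**Theorem 2.2.** *Fix $m\ge2$ and $R>0$. For all large $n$, every binary code of length $n$ and size at least $2^{Rn}$ contains $m$ distinct words with $\mathsf{lcs}\ge(1/2+\varepsilon/2)n$.*

*Proof.* Choose $r_0$ with $\log_2(r_0+1)\le Rr_0/2$. Take $k\ge4/\varepsilon$ large enough for Theorem 2.1. Lemma 4.1 gives $m$ codewords that are $k$-uniform on disjoint windows covering $(1-2/k)n$ positions. Concatenate their common subsequences on these windows. The total length is at least $(1/2+\varepsilon)(1-2/k)n\ge(1/2+\varepsilon/2)n$. ∎

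*Proof of Theorem 1.1.* Let $C\subseteq[q]^n$ have size $2^{\Omega(n)}$. In each codeword, some two letters together occur at least $n'=\lceil2n/q\rceil$ times. Keep at least $|C|/q^2$ codewords that share this pair, and restrict each to its first $n'$ occurrences of the pair.

If $m$ of the restrictions coincide, those codewords have $\mathsf{lcs}\ge n'$. Otherwise there are $2^{\Omega(n')}$ distinct restrictions, and Theorem 2.2 applies. In both cases some $m$ codewords have $\mathsf{lcs}\ge(1+\varepsilon)n/q$. Finally, $m\le2L$. ∎

## 3 Step 1: Birthday Averaging over Offsets

**Lemma 3.1.** *There is an absolute constant $K_0$ with the following property. Suppose a uniform sequence has $\gamma\le1/2+\varepsilon$, where $0<\varepsilon\le m^{-2}$. If $\ell\le D$ and $a(\ell)\le v\le1/(2m)$, then*
$$a(D)\le K_0m^4\big(v\ell/D+v^3+\sqrt\varepsilon\big).$$

### 3.1 The Averaging Rules

For $t\in[0,N]^m$, let $f(t)$ be the supremum of the lengths of run words that fit in $[0,t_i)$ in the $i$-th word for every $i$. The function $f$ is nondecreasing and $1$-Lipschitz in each coordinate. So $0\le\partial_if\le1$ almost everywhere.

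Write $\xi_i$ for the $i$-th word evaluated at $t_i$, and use the same convention for other statistics. Where all the $\xi_i$ are equal, a run word can be extended along the diagonal, so $\sum_i\partial_if\ge1$ there. For $s=\pm1$ put
$$U_s=\prod_j(1+s\xi_j),\qquad U_s^i=\prod_{j\ne i}(1+s\xi_j).$$
It follows that, almost everywhere,
$$\sum_iU_s^i\,\partial_if\ge\tfrac12U_s. \tag{3}$$

Only finitely many statistics will be used. Choose $S=o(N)$, with $S\to\infty$, so that the error in (2) is $o(S)$ for all of them. Let $t_i=\tau+S\zeta_i$, where $\tau$ is uniform on $[0,N-S]$ and the $\zeta_i$ are independent with a fixed smooth density compactly supported in $(0,1)$. Write $\langle\cdot\rangle$ for expectation over this $t$.

**Claim 3.2.** *The following hold.*

1. *$\sum_i\langle\partial_if\rangle\le\gamma+o(1)$.*
2. *For statistics $g_j$, we have $\langle\prod_jg_j(t_j)\rangle=\prod_j\overline{g_j}+o(1)$.*
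3. *If $\Psi$ is Lipschitz in $t_i$ and $t_k$, and $\|\Psi\|_\infty=o(S)$, then $\langle\partial_k\Psi\,\partial_if-\partial_i\Psi\,\partial_kf\rangle=o(1)$.*
4. *For statistics $g_j$, we have $\langle\partial_if\prod_{j\ne i}g_j(t_j)\rangle=\langle\partial_if\rangle\prod_{j\ne i}\overline{g_j}+o(1)$.*

*Proof.* For (1), integrate over $\tau$ and use Fact 1.4. For (2), fix $\tau$, use independence, and integrate each factor by parts using (2).

For (3), fix $\tau$ and let $\chi$ be the density of $t$. The expression equals $\int\Psi(\partial_i\chi\,\partial_kf-\partial_k\chi\,\partial_if)$. To see this, mollify $f$ and integrate by parts; the mixed derivatives of $f$ cancel. The integral is $O(\|\Psi\|_\infty/S)$.

For (4), replace the factors by their means one at a time. To replace $g_k$, apply (3) with $\Psi$ equal to $\int_0^{t_k}(g_k-\overline{g_k})$ times the other factors. This $\Psi$ does not depend on $t_i$. ∎

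### 3.2 The Weights

Abbreviate $A=A_D$, $B=B_D$ and $a=a(D)$. Then $a\le v$ by Fact 1.6(2). Matching a single letter shows $|\overline\xi|\le2\varepsilon$. In this section, $O(\cdot)$ hides absolute constants. Define
$$\psi_i=\frac{A_i+B_i}2,\qquad \rho_{ij}=-\frac{A_iB_j+A_jB_i}2,\qquad w_s=1+\frac1{m^2}\Big(s\sum_i\psi_i+\sum_{i<j}\rho_{ij}\Big).$$
Since $|\psi_i|,|\rho_{ij}|\le1$, the weights $w_s$ are nonnegative.

The terms of $w_s$ that involve word $i$ contribute the *interaction*
$$E_i=\sum_{s=\pm1}\Big\langle\Big(s\psi_i+\sum_{j\ne i}\rho_{ij}\Big)U_s^i\,\partial_if\Big\rangle .$$

**Claim 3.3.** $\big|\sum_iE_i\big|=O\big(m^3av\ell/D+m^4av^3\big)+o(1)$.

*Proof.* Put $\hat\xi=A_\ell$, so that $\xi-\hat\xi=\ell\hat\xi'$. Put $M=|A|+|B|$. By Cauchy–Schwarz,
$$\overline{|\hat\xi|}\le v,\qquad \overline M\le2a,\qquad \overline{M|\hat\xi|}\le2av. \tag{4}$$

**Smoothing.** In each $U_s^i$, replace the $\xi_k$ by $\hat\xi_k$ one at a time. Each error term has the form $\pm\langle G\,\ell\hat\xi_k'\,Q\,\partial_if\rangle$. Here $G$ is $\psi_i$ or $\rho_{ij}$, and $Q\ge0$ is a product of factors $1+s\xi_l$ or $1+s\hat\xi_l$ with $l\ne i,k$.

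Claim 3.2(3), with $\Psi=\ell\hat\xi_kGQ$, bounds its absolute value by
$$\ell\,\big\langle|\hat\xi_k|\,(|\partial_iG|+|\partial_kG|)\,Q\big\rangle+o(1).$$
By (1), we have $|\psi_i'|\le M_i/D$, $|\partial_i\rho_{ij}|\le M_j/D$ and $|\partial_j\rho_{ij}|\le M_i/D$. Every factor of $Q$ is at most $2$ and has mean at most $1+2\varepsilon$. So Claim 3.2(2) and (4) bound the error by $O(av\ell/D)+o(1)$. There are $O(m^3)$ such errors.

**Higher-order terms.** Expand the smoothed products and sum over $s$. Then $\psi_i$ multiplies the monomials of odd degree in the $\hat\xi_k$, and $\rho_{ij}$ multiplies those of even degree.

By (4) and $mv\le1/2$, the monomials of degree at least three contribute $O(a(mv)^3)$ for each $\psi_i$. Since $|\rho_{ij}|\le M_iM_j$, those of degree at least two contribute $O(a^2(mv)^2)$ for each $\rho_{ij}$. The total is $O(m^4av^3)$.

**Cancellation.** What remains is $2\sum_{i\ne j}\langle(\psi_i\hat\xi_j+\rho_{ij})\partial_if\rangle$. Change each $\hat\xi_j$ back to $\xi_j$, at the same cost as in the smoothing step. Define
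$$\Psi_{ij}=\frac D2(B_iA_j-A_iB_j).$$
Equation (1) gives $\partial_j\Psi_{ij}=\psi_i\xi_j+\rho_{ij}$. Since $\Psi_{ji}=-\Psi_{ij}$, the terms $(i,j)$ and $(j,i)$ add up to
$$2\langle\partial_j\Psi_{ij}\,\partial_if-\partial_i\Psi_{ij}\,\partial_jf\rangle .$$
This is $o(1)$ by Claim 3.2(3). ∎

### 3.3 Proof of Lemma 3.1

Let $\beta_n$ be the limit of $\sum_s\langle w_sU_s\rangle$ when the sums and products run over only $n$ of the words, still with the coefficient $1/m^2$. By Claim 3.2(2) and Fact 1.6(1),
$$\begin{aligned}\beta_n&=\sum_s\Big[(1+s\overline\xi)^n+\frac n{m^2}(s\overline\xi+a^2)(1+s\overline\xi)^{n-1}-\frac1{m^2}\binom n2(\overline\xi+sa^2)^2(1+s\overline\xi)^{n-2}\Big]\\&=2+\frac{2na^2-n(n-1)a^4}{m^2}+O(m\varepsilon).\end{aligned}$$

Multiply (3) by $w_s$, sum over $s$, and average. In the $i$-th summand, apply Claim 3.2(4) to the terms of $w_s$ that do not involve word $i$. With Claim 3.2(1), this gives
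$$\beta_{m-1}\gamma+\frac1{m^2}\sum_iE_i\ge\frac{\beta_m}2-o(1).$$

We have $\gamma\le1/2+\varepsilon$ and $0\le\beta_{m-1}=O(1)$. Also $(m-1)a^2\le1/2$, so
$$\frac{\beta_m-\beta_{m-1}}2\ge\frac{a^2}{2m^2}-O(m\varepsilon).$$
By Claim 3.3,
$$a^2\le O(m^3\varepsilon)+O(m^4)\,a\,(v\ell/D+v^3).$$
Solving this quadratic inequality for $a$ proves the lemma. ∎

## 4 Step 0: Uniform Windows

**Lemma 4.1.** *Fix $m$, $k$, $R>0$, and $r_0$ with $\log_2(r_0+1)\le Rr_0/2$. For all large $n$, every binary code of length $n$ and size at least $2^{Rn}$ contains $m$ distinct words that are $k$-uniform on each of a family of disjoint windows. These windows cover at least $(1-2/k)n$ positions.*

*Proof.* Let $Q$ be the number of patterns of length at most $k$, and put $J=16k^3Q$. Choose a multiple $N_0\ge2k^2$ of $r_0$ with $Q\log_2(N_0+1)\le RN_0/4$. Put $N_j=N_0(4k)^j$. Ignore fewer than $N_J$ final positions, so that the rest splits into *level-$j$ intervals* of length $N_j$ for each $j\le J$.

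For each codeword, record the number of letters $+1$ in every block of length $r_0$. Record also the number of occurrences of every pattern that start in every level-$0$ interval. There are at most $2^{3Rn/4}$ records, so $m$ distinct codewords share one.

For an interval $I$ of any level, let $d(I)\in[0,1]^Q$ be its vector of pattern densities. It is the same for all $m$ words. Let $\mathcal D_j\in[0,Q]$ be the average of $\|d(I)\|^2$ over level $j$.

The difference $\mathcal D_{j-1}-\mathcal D_j$ is the mean squared distance between the vector of a level-$(j-1)$ interval and that of its parent. For some $j\ge1$ it is at most $Q/J=1/(16k^3)$. By Markov's inequality, for all but a $1/k$ fraction of the level-$j$ intervals, the mean squared distance over the children is at most $1/(16k^2)$.

Take such an interval as a window, with $N=N_j$, and let $\mu$ be its density vector. In any prefix, the count of a pattern deviates from its target by at most:

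- $N/(4k)$ from the complete children;
- $N/(4k)$ from one partial child;
- $k\le N/(2k)$ from occurrences that cross the end of the window.

So the window is $k$-uniform. ∎

## 5 Step 2: Composition Through a Random Hub

**Lemma 5.1.** *There is an absolute constant $c_1>0$ with the following property. Suppose a uniform sequence has $\alpha(r)\ge\alpha>0$ and, for some $D\ge r$,*
$$a(D)^2\le g:=\frac{c_1\alpha^4r}{mD}.$$
*Then $\gamma\ge1/2+g/2$.*

The *hub* $z$ has $\lceil(1/2+g)N/D\rceil$ runs with alternating letters. Their lengths are independent exponential variables of mean $D$. "With high probability" means with probability $1-o(1)$.

**Claim 5.2.** *For each of the $m$ words, with high probability one can delete a total length of at most $gN/(4m)+O(1)$ from $z$ so that the rest fits in $[0,N)$.*

*Proof of Lemma 5.1.* With high probability, $z$ has length $(1/2+g)N-o(N)$ or more and Claim 5.2 holds for all $m$ words. Delete from $z$ everything that any of the words deletes. The remainder fits in all of them and has length at least $(1/2+3g/4)N-o(N)$. Apply Fact 1.4. ∎

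The rest of the section proves Claim 5.2. Fix one word, write $B=B_D$, and set
$$\theta=\frac\alpha{96},\qquad h=\frac{\alpha r}{64},\qquad \delta=\frac h{8m}.$$

### 5.1 A Potential for the Greedy Embedding

To *advance* a pointer $t$ by a run $s^X$ is to move it to the least $t'\ge t$ such that $[t,t']$ has $X$ letters $s$. This operation is monotone in $t$. Define
$$G_s(t)=\int_0^t\mathbf 1[\xi=s]\,(1-sB)\;-\;\frac{sD}2B(0).$$
Each $G_s$ is nondecreasing. By (1) and Fact 1.6(1),
$$G_{-s}(t)-G_s(t)=sDB(t),\qquad G_s(N)=\tfrac12(1-a(D)^2)N+o(N). \tag{5}$$

**Claim 5.3.** *If $X$ is exponential with mean $D$ and $t'$ is $t$ advanced by $s^X$, then $\mathbb E\,G_{-s}(t')=G_s(t)+D$. Moreover, $|G_{-s}(t')-G_s(t)|\le2X+D$.*

*Proof.* Let $t(y)$ be $t$ advanced by $s^y$. Then
$$G_s(t')-G_s(t)=\int_0^X\big(1-sB(t(y))\big)\,dy.$$
Since $\Pr[X>y]$ is $D$ times the density of $X$ at $y$, the expectation is $D-sD\,\mathbb EB(t')$. Now add the first identity of (5). The bound follows from $|B|\le1$. ∎

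Let $I_j=[jD,(j+1)D)$. Call $I_j\subseteq[0,N)$ *useful* if both of the following hold:

- $|B|\le\theta$ throughout its *zone* $[(j-1)D,(j+11)D]$;
- the average of $|\eta_r|$ over $I_{j+1}$ is at least $\alpha/2$.

By (1), an interval of length $D$ inside such a zone has $|\int\xi|\le3\theta D$. So it has at least $0.4D$ letters of each kind.

**Claim 5.4.** *If $c_1\le10^{-9}$, there are at least $(\alpha/4-o(1))N/D$ useful intervals.*

*Proof.* Since $|\eta_r|\le1$, at least an $\alpha/2-o(1)$ fraction of the intervals meet the second condition.

The function $B$ is $(2/D)$-Lipschitz. So if $|B|>\theta$ somewhere in $I_j$, then $\int_{I_j}B^2\ge\theta^3D/16$. Each such interval spoils at most $12$ zones. The first condition therefore fails for at most a fraction $192\,a(D)^2/\theta^3+o(1)$. This is at most $\alpha/4+o(1)$, because $a(D)^2\le c_1\alpha^4$. ∎

### 5.2 Choosing the Deletions

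We process the runs of $z$ in order, advancing a pointer $t$ from $0$. A counter $\Gamma$, initially zero, records the savings. Deletions are tried in *episodes*.

**Starting an episode.** Suppose that no episode is running, $t$ lies in a useful interval, and $\Gamma<2gN$. The next run $s^X$ then starts an episode. We create a shadow pointer $t^-=t$. We advance $t$ by $s^X$ and $t^-$ by $s^{\max(X-\delta,0)}$. Later runs of the episode advance both pointers in full.

**Ending an episode.** After each run of the episode, put
$$\Delta=G_{s'}(t)-G_{s'}(t^-)\ge0,$$
where $s'$ is the letter opposite to that of the run just processed.

- If $\Delta\ge h$, the episode *succeeds*. We make the deletion, set $t:=t^-$, and add $\Delta$ to $\Gamma$.
- If $\Delta\le\delta/4$, the episode *fails*, and we discard $t^-$.
- Otherwise the episode continues.

At all times, the processed part of $z$, less the deletions made, fits before $t$. There are at most $2gN/h+1$ successes, and each deletes at most $\delta$. So the total deleted length is at most $gN/(4m)+\delta$. It remains to show that $t\le N$ at the end, with high probability.

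By Claim 5.3, a run that continues an episode changes $\Delta$ to a value $\Delta'$ with $\mathbb E\Delta'=\Delta$. For the first run of an episode, memorylessness, Claim 5.3 and (5) give
$$\mathbb E\Delta=(1-e^{-\delta/D})\,D\,(1-sB(t))\in[\delta/2,\,2\delta], \tag{6}$$
where $t$ is the pointer before that run.

**Claim 5.5.** *If a run continues an episode while $t$ lies in a useful interval, then $\mathbb E|\Delta'-\Delta|\ge\alpha\Delta/1000$.*

*Proof.* Let $t\in I_j$, and let the run have letter $s$. We have $G_s(t)-G_s(t-D)\ge0.4D(1-\theta)>h>\Delta$, so $t^->t-D$. Let $d>0$ be the number of letters $s$ in $[t^-,t]$. Then $|\Delta-d|\le\theta d$ and $d\le2h$.

Let $J_y$ be the interval between the two pointers after both advance by $s^y$. It has exactly $d$ letters $s$. For $0<y\le4D$ it lies in the zone of $I_j$, so the resulting value $\Delta'(y)$ satisfies
$$|\Delta'(y)-\Delta|\ge\Big|\int_{J_y}\xi\Big|-\theta|J_y|. \tag{7}$$

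By averaging over offsets, there is a progression $q_0<q_1<\cdots$ of step $r$ in $[(j+1)D,(j+3)D]$, with at most $3D/r$ points, such that
$$\sum_l\Big|\int_{q_l}^{q_{l+1}}\xi\Big|\ge\frac{\alpha D}2 .$$

Fix $y_0\in(0,d)$. The intervals $J_y$ with $y\in y_0+d\mathbb Z$ and $0<y\le4D$ are consecutive and cover this progression. Each has $|J_y|\le|\int_{J_y}\xi|+2d$. So subdividing one of them at the points $q_l$ raises its sum of absolute integrals by at most $2d$. At most $3D/r$ of them are subdivided. Hence
$$\sum_y\Big|\int_{J_y}\xi\Big|\ge\frac{\alpha D}2-2d\cdot\frac{3D}r\ge\frac{\alpha D}4 .$$

Integrating over $y_0$ gives $\int_0^{4D}|\int_{J_y}\xi|\,dy\ge\alpha dD/4$. Each point of the zone lies in $J_y$ for a set of $y$ of measure at most $d$, so $\int_0^{4D}|J_y|\,dy\le12dD$. By (7),
$$\int_0^{4D}|\Delta'(y)-\Delta|\,dy\ge\frac{\alpha dD}8 .$$
The run length has density at least $e^{-4}/D$ on $[0,4D]$, and $d\ge\Delta/2$. The claim follows. ∎

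### 5.3 Proof of Claim 5.2

Every sum below has $O(N)$ terms with bounded conditional second moments, by Claim 5.3. Fact A.1 therefore lets us replace its terms by their conditional expectations, with error $o(N)$ and with high probability. Let $n_e$ be the number of episodes.

**Episodes produce savings.** By (6), the final values of $\Delta$ over all episodes add up to at least $\delta n_e/2-o(N)$. Failures contribute at most $\delta n_e/4$, and an unfinished episode contributes less than $h$. Thus
$$\Gamma\ge\delta n_e/4-o(N). \tag{8}$$

**Fluctuations end episodes.** For a continuing run, put $\phi=\mathbb E|\Delta'-\Delta|/\Delta$. Since $\mathbb E\Delta'=\Delta$, Cauchy–Schwarz gives $\phi^2\Delta^2\le4\Delta\,\mathbb E(\sqrt{\Delta'}-\sqrt\Delta)^2$. Therefore
$$\sqrt\Delta-\mathbb E\sqrt{\Delta'}=\frac{\mathbb E(\sqrt{\Delta'}-\sqrt\Delta)^2}{2\sqrt\Delta}\ge\frac{\phi^2\sqrt\Delta}8\ge\frac{\phi^2\sqrt\delta}{16}.$$
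The first value of $\sqrt\Delta$ in an episode has expectation at most $\sqrt{2\delta}$, and the last is nonnegative. Summing over all episodes gives $\sum\phi^2\le23n_e+o(N)$. By Claim 5.5, at most $23\cdot10^6\alpha^{-2}n_e+o(N)$ continuing runs begin in useful intervals.

**Useful intervals are visited.** Imagine the hub extended forever. For a useful $I_j$, consider the first run that takes $t$ beyond $jD$. Its remaining length at $jD$ is again exponential with mean $D$. So, conditioned on the past, it ends in $I_j$ with probability at least $1-e^{-0.4}>0.3$.

Suppose that at the end of the actual hub $t>N$ and $\Gamma<2gN$. Then all useful intervals were crossed. By Claim 5.4, at least $0.07\alpha N/D$ runs ended in useful intervals.

Apart from the last run of the hub, each such run is followed by a success, by the start of an episode, or by a continuing run that begins in a useful interval. Hence
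$$0.07\,\alpha N/D\le(2+23\cdot10^6\alpha^{-2})\,n_e+o(N).$$
Together with (8), this gives $\Gamma\ge c_2\alpha^4rN/(mD)$ for an absolute constant $c_2>0$. Taking $c_1\le c_2/2$ contradicts $\Gamma<2gN$.

So with high probability, either $t\le N$ or $\Gamma\ge2gN$ at the end.

**Savings make room.** Each run raises the potential of $t$ by $D$ in expectation, by Claim 5.3. Each success lowers it by exactly the amount added to $\Gamma$. Let $s$ be the letter opposite to that of the last run. If $\Gamma\ge2gN$, then at the end
$$G_s(t)=(1/2+g)N-\Gamma+o(N)\le(1/2-g)N+o(N).$$
By (5) and $a(D)^2\le g$, this is less than $G_s(N)$. Since $G_s$ is nondecreasing, $t<N$. ∎

## 6 Codes with Short Lists

We use the "clean" concatenated code of [BGH17], whose inner words come from [BM14]. We extend its analysis from two codewords to $m$.

*Proof of Theorem 1.2.* Fix a small $\beta>0$, a large integer $P$, and an integer $H\ge8^{1/\beta}$.

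**Outer code.** A word of $[H]^{n'}$ has $\mathsf{lcs}\ge\beta n'$ with at most $4^{n'}H^{(1-\beta)n'}$ words. Greedy selection therefore gives $2^{n'}$ words whose pairwise $\mathsf{lcs}$ is less than $\beta n'$.

**Inner code.** Put $\Lambda=qP^H$. Encode $j\in[H]$ by the length-$\Lambda$ word that cycles through the $q$ letters in runs of length $P^j$. The concatenated code has length $n=n'\Lambda$ and positive rate.

Let $z$ be a common subsequence of $m$ distinct codewords. Cut $z$ into at most $mn'$ pieces, each of which lies in a single inner block of every codeword. Call a piece *bad* if two of its $m$ blocks encode the same outer symbol.

**Bad pieces.** Fix two codewords. Their pairs of equal blocks that share a piece form a bipartite graph without crossings. A maximal matching in it is a common subsequence of the outer words, so it has fewer than $\beta n'$ edges. Its endpoints cover the graph, and each block holds at most $\Lambda$ letters of $z$. Summing over the pairs of codewords, the bad pieces have total length at most $m^2\beta n$.

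**Other pieces.** Let $z'$ be any other piece, and let $T$ be the largest run length among its $m$ blocks. In that block, $z'$ spans at least $|z'|$ positions. It also splits into at most $\Lambda/T$ constant stretches.

Every other block has run length at most $T/P$. There a constant stretch of length $y$ spans at least $qy-qT/P$ positions. So the $m$ spans of $z'$ add up to at least $(1+(m-1)q)|z'|-mq\Lambda/P$.

The spans of different pieces are disjoint in each codeword. Thus
$$mn\ge(1+(m-1)q)(|z|-m^2\beta n)-m^2qn/P.$$
Letting $\beta\to0$ and $P\to\infty$ brings the bound on $|z|/n$ arbitrarily close to
$$\frac m{1+(m-1)q}=\frac{L+1}{Lq+1}.\qquad ∎$$

## Appendix A: A Probability Tool

**Fact A.1.** *Let $Y_1,\dots,Y_n$ be adapted to a filtration $(\mathcal F_j)$, with $n=O(N)$ and $\mathbb E[Y_j^2\mid\mathcal F_{j-1}]=O(1)$. With probability $1-o(1)$, every partial sum of the variables $Y_j-\mathbb E[Y_j\mid\mathcal F_{j-1}]$ has absolute value at most $N^{2/3}$.*

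This is Doob's $L^2$ maximal inequality, applied to a martingale of variance $O(N)$.
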